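\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\DeclareMathOperator{\QH}{QH}
\DeclareMathOperator{\OG}{OG}
\DeclareMathOperator{\IG}{IG}
\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\lev}{lev}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\pl}{{+}}
\newcommand{\mi}{{-}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Positivity and quantum cohomology of flag varieties]
{Positivity determines the quantum cohomology of flag varieties of higher Picard rank}
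\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X=G/P$, where $G$ is simple of any Lie type and $P$ is not maximal. We prove that the Schubert basis of $\QH(X)$ has no non-trivial homogeneous deformation with non-negative structure constants. When $P$ is maximal and $G$ is classical, the same holds except for the odd quadrics and the Lagrangian Grassmannians, where it fails. In equivariant quantum cohomology it holds for every flag variety. These results extend a theorem of Buch and Wang about Grassmannians of type A.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to decide when the Schubert classes of a flag variety can be recognized, inside its small quantum cohomology ring, by the signs of their structure constants. When they can, a presentation of the ring determines all three point, genus zero Gromov-Witten invariants.

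Let $X=G/P$ be a complex flag variety, with root system $\Phi$, simple roots $\Delta$, and Weyl group $W$. We write $\Phi_P$, $\Delta_P$, $W_P$ for the same data of the Levi subgroup, and call the nodes of $\Delta\smallsetminus\Delta_P$ \emph{marked}. Each minimal coset representative $w\in W^P$ gives Schubert varieties $X_w$ and $X^w$, of dimension and codimension $\ell(w)$ respectively. The classes $\s_w=[X^w]$ form a basis of $\QH(X)$ over $\R[q]$, where there is one variable $q_k$ for each marked node.

A \emph{positive basis} is an $\R[q]$-basis $\{\tau_w\}$ of $\QH(X)$ such that $\tau_w$ is homogeneous of degree $\ell(w)$, $\tau_w\equiv\s_w$ modulo $\langle q\rangle$, and every product $\tau_u\star\tau_v$ is a non-negative combination of the elements $q^d\tau_w$. We say that $X$ is \emph{rigid} if its only positive basis is the Schubert basis.

Fomin, Gelfand, and Postnikov \cite{FGP} made a conjecture that amounts to the rigidity of the variety of complete flags in $\C^n$. Buch and Wang \cite{BW}, answering a question of Fulton, proved that Grassmannians of type A are rigid. They also treated even quadrics, $\OG(n,2n)$ for $n\le6$, and some small flag varieties of type A. They observed that $\LG(2,4)$ is not rigid, and conjectured that all simply laced flag varieties are rigid. Li and Li proved rigidity for $\IG(2,2n)$ with $n\ge3$; see the account of Shifler \cite{Sh}, who obtained a variant for $\IG(2,2n+1)$. Our main result shows that any failure of rigidity comes from Picard rank one, whether or not the root system is simply laced.

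\begin{thm}\label{thm:main}
If $G$ is simple and $P$ is not maximal, then $G/P$ is rigid. A flag variety of a semisimple group is rigid if and only if the flag varieties of its simple factors are rigid.
\end{thm}

\begin{thm}\label{thm:classical}
A flag variety of classical type is rigid if and only if none of its factors is a quadric $Q^{2n-1}$ or a Lagrangian Grassmannian $\LG(n,2n)$ with $n\ge2$. Moreover, $E_6/P_1$ is rigid, while $E_7/P_7$ and $F_4/P_4$ are not.
\end{thm}

Thus the conjecture of Buch and Wang holds in types A and D, and in type E when $P$ is not maximal, but it fails for $E_7/P_7$. The classification is not quite complete. We do not decide the remaining $21$ varieties $G/P$ with $G$ exceptional and $P$ maximal.

Buch and Wang also asked for a combinatorial characterization of the equivariant ring $\QH_T(X)$. Here there are no exceptions. Write $H_T^*(\pt)=\R[t]$, where the variables $t_i$ are the simple roots, with the sign for which the structure constants of the Schubert basis have non-negative coefficients \cite{Mi}.

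\begin{thm}\label{thm:equiv}
Let $X$ be any flag variety. Let $\{\tau_w\}$ be a homogeneous $\R[t,q]$-basis of $\QH_T(X)$ that agrees with the equivariant Schubert basis modulo $\langle q\rangle$, and whose structure constants are polynomials with non-negative coefficients. Then $\{\tau_w\}$ is the Schubert basis.
\end{thm}

Our method is to study the leading term $A$ of the change of basis. Its commutator with a divisor can have negative entries only where the quantum Chevalley formula has a term. On the other hand, the hard Lefschetz theorem forces some negative entry to exist. Applying this to both the base and the fiber of a projection $G/P\to G/Q$ shows that $A$ involves only one variable $q_k$, and so comes from a fiber of Picard rank one. We then use lines in the base to rule out deformations of that fiber. The use of Seidel classes goes back to \cite{BW}, and the filtration attached to a projection is that of Leung and Li \cite{LL}.

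Section~\ref{sec:bases} contains the general tools and the non-rigid examples. Section~\ref{sec:grass} treats isotropic Grassmannians. Theorems \ref{thm:main} and \ref{thm:classical} are proved in Section~\ref{sec:fib}, and Theorem~\ref{thm:equiv} in Section~\ref{sec:equiv}.

\section{Positive bases}\label{sec:bases}

\subsection{Notation}

Simple roots are numbered as in Bourbaki, and $\om_i$ are the fundamental weights. Set $R_P=\Phi^+\smallsetminus\Phi_P$. Degrees are elements of the coroot lattice modulo the coroots of $\Phi_P$, and $|d|=\deg q^d=\sum_{\ga\in R_P}\pr\ga d$. For any $w\in W$, we let $\s_w$ be the class of the coset $wW_P$. Its degree is $\ell_P(w)=\#\{\ga\in R_P: w\ga<0\}$. The identity is $e$, the largest element of $W^P$ is $\pt$, the Poincar\'e dual of $w$ is $w^\vee$, and $\lessdot$ is the covering relation of the Bruhat order.

For an operator $E$ on $H^*(X)$, let $E(w\to u)$ be the coefficient of $\s_u$ in $E\s_w$. We write $E\ge0$ if all entries are non-negative. The adjoint for the Poincar\'e pairing is $E^\dagger$. A cohomology class is identified with its cup product operator, and we write
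\[ \s_x\star{}=\s_x+\sum_{d>0}q^dN_{x,d}. \]

A pair $w\to u$ in $W^P$ is an \emph{edge of degree $d$} if $wW_P=us_\al W_P$ for some $\al\in R_P$ whose coroot has degree $d$, and $\ell(w)-\ell(u)=|d|-1$. The quantum Chevalley formula \cite[Thm.~10.1]{FW} states that, for a divisor class $D$,
\[ D\star\s_w=D\s_w+\sum \pr Dd\,q^d\s_u, \]
where the sum is over the edges $w\to u$ and $d$ is the degree of the edge.

\subsection{General properties}

Given a positive basis, define $g=1+\sum_{d>0}q^dA_d$ by $g\s_w=\tau_w$. The operator $A_d$ lowers degree by $|d|$. Positivity says that $g^{-1}(\tau_x\star)g\ge0$ for all $x$. If $A_{d'}=0$ for $0<d'<d$, then the coefficient of $q^d$ gives
\begin{equation}\label{eq:first}
N_{x,d}+[\s_x,A_d]+A_d(\s_x)\ge0 .
\end{equation}
Since $N_{x,d}(w\to\pt)=0$, the entries $w\to\pt$ of \eqref{eq:first} give
\begin{equation}\label{eq:sym}
A_d+A_d^\dagger\ge0 .
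\end{equation}
Since $|d|\ge2$, divisors are not deformed. For every nef divisor $D$ we therefore have:
\begin{equation}\label{eq:div}
\text{each negative entry of $[D,A_d]$ lies at an edge of degree $d$.}
\end{equation}

For an ample class $h$, set $\varphi(E)=\sum_{i,j\ge0}\int_X h^iE(h^j)$. This is a combination of all entries of $E$ with strictly positive coefficients.

\begin{lemma}\label{lem:lef}
Let $E$ be a homogeneous operator that lowers degree. Then $\varphi([h,E])=0$. If $[h,E]\ge0$, then $E=0$.
\end{lemma}

\begin{proof}
The sum $\varphi([h,E])$ telescopes to zero, because $E(1)=0$ and $\int_X\circ E=0$. So $[h,E]\ge0$ implies that $E$ commutes with $h$. Let $p$ be a primitive class of degree $i$. Then $h^{\dim X-2i+1}$ kills $p$, and hence $Ep$. By hard Lefschetz this power is injective in degrees below $i$, so $Ep=0$. The primitive classes generate $H^*(X)$ over $\R[h]$.
\end{proof}

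We need some facts about edges; compare \cite{BM,LS}. Call a root $\al$ \emph{$P$-dominant} if $\pr\ga{\al^\vee}\ge0$ for all $\ga\in\Phi_P^+$. For $\al\in R_P$ put
\[ I(\al)=\{\ga>0:s_\al\ga<0\},\qquad I_P(\al)=\{\ga\in R_P:s_\al\ga\notin R_P\}. \]
The set $R_P\smallsetminus I_P(\al)$ is stable under $s_\al$. Hence $|\al^\vee|=\sum_{\ga\in I_P(\al)}\pr\ga{\al^\vee}$. All terms of this sum are positive, and $\al$ contributes $2$. For the same reason, every $x\in W$ satisfies
\begin{equation}\label{eq:length}
\ell_P(xs_\al)-\ell_P(x)=\sum_{\ga\in I_P(\al)}\bigl([xs_\al\ga<0]-[x\ga<0]\bigr)\le\#I_P(\al)\le|\al^\vee|-1,
\end{equation}
where a bracket is $1$ if its condition holds and $0$ otherwise.

\begin{lemma}\label{lem:edge}
Let $w\to u$ be an edge of degree $d$, with $wW_P=s_\be uW_P$ and $\be>0$. Set $\al=u^{-1}\be$.
\begin{itemize}
\item[(a)] The root $\al$ is $P$-dominant and depends only on $d$.
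\item[(b)] Each $\ga\in I(\al)$ satisfies $u\ga>0>us_\al\ga$, and $\pr\ga{\al^\vee}=1$ unless $\ga=\al$. We have $\#(I(\al)\cap R_P)=|d|-1$.
\item[(c)] If $G$ is simple and $P$ is maximal, then $\be$ has full support.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $p\in W_P$ such that $\al_0=(up)^{-1}\be$ is $P$-dominant. Then $I_P(\al_0)=I(\al_0)\cap R_P$. Equality holds throughout \eqref{eq:length} for $x=up$ and $\al_0$, which gives the assertions of (b) for $up$ and $\ga\in I_P(\al_0)$. They extend to $I(\al_0)$, because each orbit of the involution $\ga\mapsto-s_{\al_0}\ga$ on this set meets $R_P$. In particular, $p\ga>0$ for all $\ga\in\Phi_P^+$ that pair positively with $\al_0^\vee$. So $\al=p\al_0$ is $P$-dominant and equals $\al_0$. As $p$ then permutes $I_P(\al)$, part (b) follows.

Suppose that another edge of degree $d$ gives a root $\al'\ne\al$. The two coroots have the same non-zero projection to $\Delta_P^\perp$ and dominant projections to the span of $\Delta_P$. Their inner product is therefore positive, and we may assume $\pr\al{\al'^\vee}=1$. Then $s_\al\al'^\vee=\al'^\vee-\al^\vee$, so $s_\al\al'\in\Phi_P$. By (b) we have $s_\al\al'=\al'-\al$. This root pairs to $-1$ with $\al^\vee$ and to $1$ with $\al'^\vee$, contrary to dominance.

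In (c), dominance implies that $\al$ has full support, so $I(\al)$ spans the root space. For $\al\ne\ga\in I(\al)$, the expression $\be=u\ga+(-us_\al\ga)$ is a sum of positive roots. Thus $uI(\al)$ lies in the span of the support of $\be$.
\end{proof}

\subsection{The Seidel representation}

For a minuscule coweight $\la$, let $z_\la\in W$ be the element that makes negative exactly the positive roots $\ga$ with $\pr\ga\la=1$. Together with $z_0=e$, these elements form a group, which the map $z_\la\mapsto\la$ identifies with the coweights modulo the coroots. By \cite[Thm.~1]{CMP} we have in $\QH(X)$
\begin{equation}\label{eq:seidel}
\s_{z_\la}\star\s_w=q^{\la-w^{-1}\la}\,\s_{z_\la w}.
\end{equation}
The first step of the next proof is borrowed from \cite{BW}.

\begin{prop}\label{prop:seidel}
Let $G$ be simple and $P$ maximal. A positive basis that contains $\s_{z_\la}$ for some $\la\neq0$ is the Schubert basis.
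\end{prop}

\begin{proof}
Let $\om$ be the marked fundamental weight. Put $z=z_\la$, $S=\s_z\star$, and $\lev(w)=\pr{\om-w\om}\la$. The non-negative matrix $g^{-1}Sg$ has a power equal to a power of $q$, so it is a monomial matrix. Write $S\tau_w=c_wq^{e_w}\tau_{w'}$. The left side contains $q^{\lev(w)}\s_{zw}$ with coefficient one, so $e_w\le\lev(w)$. Taking determinants gives $\sum e_w=\sum\lev(w)$. It follows that $S\tau_w=q^{\lev(w)}\tau_{zw}$, that is, $g$ commutes with $S$.

A non-zero entry $w\to u$ of $A_d$ thus yields an off-diagonal entry of $g$ of $q$-degree $d+\lev(u)-\lev(w)$. This degree must be positive, so $A_d$ lowers levels by less than $d$. The ample generator $h$ does not lower levels, whereas an edge of degree $d$ lowers the level by exactly $d$, by Lemma~\ref{lem:edge}(c). If $d$ is minimal with $A_d\ne0$, then \eqref{eq:div} gives $[h,A_d]\ge0$, contrary to Lemma~\ref{lem:lef}.
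\end{proof}

\subsection{Examples}

Let $G$ be simple, with highest root $\theta$, and write $\theta^\vee=\sum a_i\al_i^\vee$. Define $\partial\s_w=\sum_{s_iw<w}a_i\s_{s_iw}$. Lam and Shimozono \cite[Prop.~11.2]{LS} proved that
\begin{equation}\label{eq:LS}
\s_{s_\theta}\star\s_w=[w^{-1}\theta\in R_P]\;q^{\theta^\vee-w^{-1}\theta^\vee}\s_{s_\theta w}+q^{\theta^\vee}\partial\s_w .
\end{equation}

\begin{example}\label{ex:min}
Grassmannians of type A, even quadrics, maximal orthogonal Grassmannians, and $E_6/P_1$ each have a class $\s_{z_\la}\ne1$ of degree less than $\deg q$. This class cannot be deformed, so these varieties are rigid by Proposition~\ref{prop:seidel}.
\end{example}

\begin{example}\label{ex:nonrigid}
Let $X$ be $Q^{2n-1}$ or $\LG(n,2n)$ with $n\ge2$, or $E_7/P_7$, or $F_4/P_4$. The marked node $k$ has $a_k=1$ and $\al_k\perp\theta$. So \eqref{eq:LS} gives $\s_{s_k}\star\s_{s_\theta}=q+\s_z$, where $zW_P=s_\theta s_kW_P$.

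For $x\in W^P$ set $\mu_i=\pr{x\om_k}{\al_i^\vee}$, $\mu_0=-\pr{x\om_k}{\theta^\vee}$, and $a_0=1$, so that $\sum_{i\ge0}a_i\mu_i=0$. By \eqref{eq:LS} and the Chevalley formula, the coefficient of $q\s_x$ in $\s_{s_k}\star\s_{s_\theta}\star\s_x$ is $\sum_{i\ge0}a_i\max(0,-\mu_i)$. This is at least $2$ unless $x\om_k=\om_i-\om_j$ with $a_i=a_j=1$, where $\om_0=0$. In each of our cases the only such weights in $W\om_k$ are $\pm\om_k$. Hence $\s_z\star\s_x$ contains $q\s_x$ for $x\ne e,\pt$. Equivalently, $\s_x\star\s_{x^\vee}$ contains $q\s_{z^\vee}$.

For $0<c\le1$, replace $\s_\pt$ by $\tau_\pt=\s_\pt+cq\s_{z^\vee}$ and keep all other classes. The class $\s_\pt$ occurs in $\s_x\star\s_y$ only for $y=x^\vee$, and then with coefficient one. So $\s_x\star\s_y$ is non-negative in the new basis unless $\{x,y\}=\{e,\pt\}$. This settles all products of the new basis except $\tau_\pt^2$ when $z^\vee=e$. In that case $X$ is a quadric, $\s_\pt^2=q^2$, and $\tau_\pt^2=2cq\tau_\pt+(1-c^2)q^2$. Therefore $X$ is not rigid.
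\end{example}

\section{Isotropic Grassmannians}\label{sec:grass}

\subsection{Words}

In this section $X$ is $\OG(k,2n+1)$ with $2\le k\le n-1$, or $\OG(k,2n)$ with $2\le k\le n-2$, or $\IG(k,2n)$ with $2\le k\le n$. Let $h$ be the ample generator and $r=\deg q$.

We record $w\in W^P$ by the coordinates of $w(\ep_1+\dots+\ep_k)$. They form a word of length $n$ in the letters $\pl<0<\mi$, with $k$ non-zero letters. Among the rearrangements of a word, $\ell$ equals the number of inversions up to a constant.

A word has \emph{level} $0$, $1$, or $2$ if its first letter is $\pl$, $0$, or $\mi$. The level is weakly increasing in the Bruhat order. We write $E_{ij}$ for the block of an operator $E$ that maps level $j$ to level $i$. The words of level $0$ index the Schubert classes of the subvariety $X'$ of subspaces containing the first basis vector. This is an isotropic Grassmannian with parameters $k-1$ and $n-1$.

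Let $\zeta=\mi\pl^{k-1}0^{n-k}$. Then $\s_\zeta$ is the Seidel class of $\la=\ep_1$ in the orthogonal case, and it is $\s_{s_\theta}$ in the symplectic case. By \eqref{eq:seidel} and \eqref{eq:LS}, cup product with $\s_\zeta$ kills levels $1$ and $2$ and sends $\s_{\pl w}$ to $\s_{\mi w^*}$. Here $w^*=w$, except in type D, where the last letter changes sign. We use this map to identify both levels $0$ and $2$ with $H^*(X')$. Then $h_{00}=h_{22}=h'$ is ample on $X'$. The block $M=A_{02}$ of an operator $A$ becomes an operator on $H^*(X')$, and we have
\begin{equation}\label{eq:blocks}
\begin{gathered}
{[\s_\zeta,A]}_{21}=A_{01},\qquad [\s_\zeta,A]_{10}=-A_{12},\\
[\s_\zeta,A]_{22}=-[\s_\zeta,A]_{00}=M,\qquad [h,A]_{02}=[h',M].
\end{gathered}
\end{equation}

\subsection{Orthogonal Grassmannians}

\begin{prop}\label{prop:OG}
The orthogonal Grassmannians above are rigid.
\end{prop}

\begin{proof}
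Since $\ell(\zeta)=r$, we have $\tau_\zeta=\s_\zeta+cq$. By Proposition~\ref{prop:seidel} it suffices to show that $c=0$. Let $A=A_1$. The only non-zero block of $N_{\zeta,1}$ is the block $11$. So \eqref{eq:first} and \eqref{eq:blocks} give $A_{01}\ge0$, $A_{12}\le0$, and $c\pm M\ge0$. Thus $M$ is diagonal, with entries $M_x\le c$ and $M_e=c$.

Edges of degree one lower the level by exactly one, by Lemma~\ref{lem:edge}(c). Hence the blocks $02$, $00$, and $22$ of $[h,A]$ are non-negative. The first says that $M_x$ is weakly decreasing in $x$. With $K=h_{20}$, the other two give
\[ [h',A_{00}]-MK\ge0,\qquad [h',A_{22}]+KM\ge0 . \]
Lemma~\ref{lem:lef}, applied to $X'$, yields $\varphi(MK)\le0\le\varphi(KM)$.

We compute $K$. Let $x\lessdot x'$ have levels $0$ and $2$. The lifting property gives $x'=s_1x$, unless $x=\pl\pl w$ and $x'=\mi\mi w$. The lengths of the latter two words differ by at least $r$, so that case does not occur. Therefore $K$ sends $\s_{\mi w}$ to $2\s_{\pl w^*}$ and kills the other Schubert classes of $X'$. Since $\pl w^*\le\mi w$ in $X'$, we have $KM\le MK$. It follows that $M_{\mi w}=M_{\pl w^*}$ for all $w$, and $\varphi(MK)=0$.

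Call $w$ and $w'$ adjacent if $w'$ arises from $w$ by moving one non-zero letter to the position of a zero, with either sign. Two reflections, each raising the level, then lead from $\pl w'$ to $\mi w$. Thus $M_{\pl w'}\ge M_{\mi w}=M_{\pl w^*}$. Adjacency is symmetric and is preserved by $*$, so $M_{\pl w}+M_{\pl w^*}$ takes the same value on adjacent words. Since $k<n$, all words are connected by adjacency, and this value is $2M_e=2c$. Hence $M_{\pl w}=c$ for all $w$. Now $0=\varphi(MK)=c\,\varphi(K)$ gives $c=0$.
\end{proof}

\subsection{Symplectic Grassmannians}

Let $X=\IG(k,2n)$, so that $r=2n-k+1$ and $N_{\zeta,1}=\partial$. A short $P$-dominant root $\al\in R_P$ has $2\ep_1\in I(\al)$ with pairing $2$. By Lemma~\ref{lem:edge}, every edge therefore has $\al=\be=\theta$. The edges are the pairs $\mi w\to\pl w$, and all have degree one.

Let $\kappa$ be the top Chern class of the dual tautological bundle. It is the Schubert class of the locus $\{V\subset H\}$, for a hyperplane $H$. Order the basis of $\C^{2n}$ as $e_1,\dots,e_n,e_{-n},\dots,e_{-1}$. Let $x_1<\dots<x_k$ be the places in this list of the vectors selected by a word $x$. Part (b) below uses the kernel of a line, as in \cite{Bu}.

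\begin{lemma}\label{lem:kappa}
{\rm(a)} If $\s_w$ occurs in $\kappa\s_x$, then $x_j<w_j$ for all $j$.

{\rm(b)} If a zero precedes the first $\mi$ of $x$, then $\kappa\star\s_x$ has no terms of degree one in $q$.
\end{lemma}

\begin{proof}
(a) Let $F_\bullet$ be the standard flag and $H$ a general hyperplane. A point $V\subset H$ of $X_w$ meets $F_{w_j}\cap H$ in dimension at least $j$. The Borel subgroup fixes only one complete flag in $\C^{2n}$, so it degenerates $F_\bullet\cap H$ to $F_{\bullet-1}$. Hence $\kappa\cap[X_w]$ is the class of an effective cycle in the locus where $\dim(V\cap F_{w_j-1})\ge j$ for all $j$. This locus is the union of the $X_x$ with $x_j<w_j$ for all $j$.

(b) Let $p$ be the position of the first $\mi$, and let $E=\langle e_{-p},\dots,e_{-1}\rangle$. If $U$ is a general hyperplane in a general $V\in X^x$, then $\dim(E\cap U^\perp)\ge2$ and $E\cap U=0$. Adding to $U$ any line in $E\cap U^\perp$ gives a point of $X^x$. By semicontinuity, every hyperplane $U$ in any $V\in X^x$ is contained in a positive dimensional family of points of $X^x$ through $V$.

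A line in $X$ is a pencil of subspaces containing a fixed $U$ of dimension $k-1$, and it meets $\{V\subset H\}$ exactly when $U\subset H$. So a line that meets this locus, $X^x$, and a third variety can be deformed as a pointed line, by moving its point on $X^x$. The corresponding Gromov-Witten invariants are therefore zero.
\end{proof}

\begin{prop}\label{prop:IG}
Let $A$ lower degree by $r$. Assume, for each $\s_x\in\{h,\kappa,\s_\zeta\}$, that $[\s_x,A]$ is non-negative at all entries where $N_{x,1}$ vanishes.
\begin{itemize}
\item[(a)] $M$ is supported on the pairs $s_iu\to u$. If $M=0$, then $A=0$.
\item[(b)] If $k<n$, then $A=0$. In particular $X$ is rigid.
\end{itemize}
\end{prop}

\begin{proof}
By \eqref{eq:blocks}, $M$ has the stated support and $A_{01}\ge0$. All edges lie in the block $02$. So $M=0$ implies $[h,A]\ge0$, and then $A=0$.

Let $k<n$. Call $M(s_iu\to u)$ an $i$-entry, for $2\le i\le n$. We will show that all $i$-entries are non-positive, first for $i<n$ and then for $i=n$. The hypothesis is preserved by $A\mapsto-A^\dagger$, so at each stage it follows that the $i$-entries vanish. We use induction on the length of $w=s_iu$.

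Suppose first that $w$ covers some $x\ne u$ in $X'$. Then
\begin{equation}\label{eq:square}
0\le[h',M](x\to u)=h'(s_ix\to u)\,M(x\to s_ix)-h'(x\to w)\,M(w\to u),
\end{equation}
where the first product is absent unless $s_ix<x$. Indeed, suppose that an $m$-entry with $m\ne i$ contributed, so that $s_mx<x$ or $s_mu>u$. Then $xu^{-1}\neq e$ would be a product of $s_i$ and a reflection, and also a product of $s_m$ and a reflection. It would therefore lie in $\langle s_i,s_m\rangle$. Since $x$ and $u$ have equal length and $s_iu>u$, this forces $s_mu<u$ and $s_mx>x$, a contradiction. By \eqref{eq:square} and induction, $M(w\to u)\le0$.

Now suppose that $w$ covers only $u$. Then $w$ has a single left descent, so $w=\pl^a0^b\mi^c\pl^{c'}0^f$ with $b+f=n-k\ge1$. We cannot have $c,c'\ge1$, since one of the substitutions $0\mi^c\pl\mapsto\pl\mi^c0$ and $\mi\pl^{c'}0\mapsto0\pl^{c'}\mi$ would give another element covered by $w$. After renaming exponents, $\mi w$ appears in the following table, where $c\ge1$. The table defines a word $x$. Only the last row has $i=n$.
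\[
\begin{array}{lll}
\mi w & & x\\ \hline
\mi\pl^a0^b\pl^c0^f & b\ge2 & (\pl^a0\mi)\,0^{b-2}\,(\pl^c0)\,0^f\\
\mi\pl^a0\,\pl^c0^f & & (\pl^a0\pl^c\mi)\,0^f\\
\mi\pl^a0^b\mi^c0^f & b,f\ge1 & (\pl^a0\mi)\,0^{b-1}\,(0\mi^c)\,0^{f-1}\\
\mi\pl^a\mi^c0^f & f\ge1 & (\pl^a0\mi^{c+1})\,0^{f-1}\\
\mi\pl^a0^b\mi^c & b\ge1 & (\pl^a0\mi)\,0^{b-1}\,(\pl\mi^{c-1})
\end{array}
\]

We claim that $\s_{\mi w}$ occurs in $\kappa\s_x$. Both words lie in one orbit of the Levi subgroup indicated by the parentheses. This orbit contains $X^x\cap X_{\mi w}$, so we may check the claim in each of its factors. A block of size $p$ with one zero gives a variety of flags $U\subset U'\subset\C^p$ with $\dim U'/U=1$. There $\kappa$ contributes the class of $\{U\subset H,\ U'=U+L\}$, for a general hyperplane $H$ and line $L$.
\begin{itemize}
\item From $\pl^c0$ to $0\pl^c$: this locus is a point of $\mathbb P^c$.
\item From $\pl^a0\mi^{j+1}$ to $\mi\pl^a\mi^j0$: the locus meets the Schubert variety $\{U\subset F_{a+1}\}$ in one point.
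\item From $\pl^a0\pl^c\mi$ to $\mi\pl^a0\pl^c$: the locus meets $\{\dim(U\cap F_{a+1})\ge a\}$ in a $\mathbb P^c$, on which the class $c_c(U^*)$ of the first word has degree one.
\item From $\pl\mi^{c-1}$ to $\mi^c$: the factor is $\LG(c,2c)$, where the class of the first word is Poincar\'e dual to $\kappa$.
\end{itemize}
This proves the claim.

Since $k<n$, multiples of $\kappa$ have no terms of level $0$. By Lemma~\ref{lem:kappa}(b), the entry $x\to\pl u$ of $[\kappa,A]$ is non-negative, so
\[ \sum_{w'}\kappa(x\to w')\,A(w'\to\pl u)\le0 . \]
The terms of level $1$ are non-negative. The terms of level $2$ have $w'=\mi s_mu$. In the first four rows we have $x_{a+1}=(\mi u)_{a+1}$, so Lemma~\ref{lem:kappa}(a) allows only $m=i$. In the last row, the terms with $m\ne n$ are already known to vanish. Hence $M(w\to u)\le0$, which completes the induction.

Finally, $h$, $\kappa$, and $\s_\zeta$ have degree less than $r$. By \eqref{eq:first}, the operator $A_1$ of a positive basis satisfies our hypothesis, so it vanishes. As there are no edges of higher degree, Lemma~\ref{lem:lef} gives $g=1$.
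\end{proof}

Part (b) also holds for $k=1$, since then $r>\dim X$.

\section{Fibrations}\label{sec:fib}

\subsection{The filtration by the base}

Let $P\subset Q$, $Y=G/Q$, and $F=Q/P$. Each $w\in W^P$ factors as $w=vy$ with $v\in W^Q$ and $y\in W_Q\cap W^P$. We identify $H^*(X)$ with $H^*(Y)\otimes H^*(F)$ as a vector space, by $\s_{vy}=\s_v\otimes\s_y$. An entry $vy\to v'y'$ has \emph{base drop} $\ell(v)-\ell(v')$ and \emph{fiber drop} $\ell(y)-\ell(y')$. Fixing $v,v'$ gives a \emph{block} of an operator, which acts on $H^*(F)$. Fixing $y,y'$ gives a \emph{slice}, which acts on $H^*(Y)$. A degree is \emph{vertical} if it comes from $F$.

For $d=0$ the next lemma is due to Richmond \cite{Ri} and Ressayre \cite{Re}; see also \cite{LL}.

\begin{lemma}\label{lem:product}
Let $d$ be vertical. The coefficient of $q^d\s_{v''y''}$ in $\s_{vy}\star\s_{v'y'}$ vanishes if $\ell(v'')<\ell(v)+\ell(v')$. If equality holds, it is the corresponding structure constant of $H^*(Y)\otimes\QH(F)$. It also vanishes if $y=e$ and $d\ne0$.
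\end{lemma}

\begin{proof}
The curves being counted lie in fibers over the intersection of general translates of $Y^v$, $Y^{v'}$, and $Y_{v''}$. In the first case this intersection is empty. In the second it is finite, reduced, and contained in the open cells. Over each of its points, the three Schubert varieties cut out translates of $F^y$, $F^{y'}$, and $F_{y''}$. These are general, because the stabilizer of the point moves them independently. If $y=e$ and $d\neq0$, then the first marked point can move along the curve, so no solution is isolated.
\end{proof}

Let $h_Y$ be ample on $Y$, and let $D$ be a nef divisor on $X$ whose restriction $h_F$ to $F$ is ample. Suppose that $\bar A$ is the component of largest base drop $a$ of an operator $A$. By Lemma~\ref{lem:product},
\begin{equation}\label{eq:top}
[h_Y\otimes1,\bar A]\quad\text{and}\quad[1\otimes h_F,\bar A]
\end{equation}
are the components of $[h_Y,A]$ and $[D,A]$ of base drops $a-1$ and $a$, respectively.

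Given a positive basis, let $g_Q$ be obtained from $g$ by setting the non-vertical variables to zero.

\begin{lemma}\label{lem:fiber}
{\rm(a)} The operator $g_Q$ has no entries of positive base drop. Its component of base drop zero is block diagonal, with blocks $g_v$, and $g_e$ defines a positive basis of $\QH(F)$.

{\rm(b)} Let $d$ be vertical, with $A_{d'}=0$ for $0<d'<d$. The diagonal blocks $A^v$ of $A_d$ satisfy $A^v\ge A^{v'}$ for $v\le v'$. If $A^e=0$, then $A_d=0$. In particular, $g_e=1$ implies $g_Q=1$.
\end{lemma}

\begin{proof}
We work modulo the non-vertical variables, so that $h_Y\star$ is cup product. Suppose that $d$ is minimal such that $A_d$ has largest base drop $a>0$. In the coefficient of $q^d$ in $g_Q^{-1}h_Yg_Q$, the component of base drop $a-1$ is $[h_Y\otimes1,\bar A_d]$. It is non-negative, which contradicts Lemma~\ref{lem:lef} applied to the slices.

The component $\bar g$ of base drop zero therefore defines a basis $\bar\tau_{vy}$ of $H^*(Y)\otimes\QH(F)$ with non-negative structure constants. By homogeneity $\bar\tau_v=\s_v\otimes1$. Let $q^dE$ be a term of minimal degree among the off-diagonal blocks of $\bar g$, say in the block $v\to v'$. The products $\bar\tau_v\bar\tau_y$ show that $-E\ge0$, and the products $\bar\tau_{v'^\vee}\bar\tau_{vy}$ show that $E\ge0$. This proves (a).

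The inequalities in (b) follow from $\bar g^{-1}(h_Y\otimes1)\bar g\ge0$. If $A^e=0$, then all $A^v\le0$, and \eqref{eq:sym} gives $A^v=0$. If $A_d$ were non-zero, its largest base drop would then be negative. Edges of degree $d$ have base drop zero, so $[1\otimes h_F,\bar A_d]\ge0$. This contradicts Lemma~\ref{lem:lef} applied to the blocks.
\end{proof}

For a marked node $k$, define $Q_k$ by $\Delta_{Q_k}=\Delta_P\cup\{\al_k\}$. Let $L_k$ be the connected component of $k$ in this diagram. The fiber $F_k=Q_k/P$ has type $L_k$ and Picard rank one.

\subsection{Degrees involving several nodes}

In this subsection $d$ is a degree that involves at least two marked nodes. We assume that edges of degree $d$ exist, and let $\al$ be their root from Lemma~\ref{lem:edge}(a). For a marked node $k$ in the support of $\al$, put $Q=Q_k$ and
\[ b_0=\sum_{\ga\in R_P\cap\Phi_Q}\pr\ga{\al^\vee},\qquad \Psi=\{\delta\in\Phi_Q:\pr\delta{\al^\vee}<0\},\qquad \Psi^+=\Psi\cap\Phi^+ . \]
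Let $\Xi$ be the set of roots reached from $\al$ by simple reflections of $W_Q$, each of which increases the root. These steps define a partial order on $\Xi$. In the exceptional types we denote a root by its string of coefficients.

\begin{lemma}\label{lem:choice}
The node $k$ can be chosen so that $b_0>0$, all $\ga\in\Phi_Q$ satisfy $|\pr\ga{\al^\vee}|\le1$, and either $\Xi$ is a chain or we are in the following special case: $\al=12233321$ in type $E_8$, the marked nodes are $1$ and $4$, and $k=4$.
\end{lemma}

\begin{proof}
By dominance, every node adjacent to the support of $\al$ is marked. We may therefore assume that $\al$ has full support.

Suppose that the type is not E. Inspection of the roots shows that at most one node pairs negatively with $\al^\vee$. Moreover, each connected component of the remaining nodes contains a node that pairs positively, unless $\al$ is $1221$ or $1242$ in type $F_4$. Choose a component that contains a marked node and a positive node, and let $k$ be a marked node closest to the latter. Then $\al$ is $Q$-dominant, $\Xi=\{\al\}$, and $b_0>0$. The bound on the pairings follows from Lemma~\ref{lem:edge}(b).

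The root $1221$ is excluded by Lemma~\ref{lem:edge}(b), since $\pr{\al_2}{\al^\vee}=2$. For $1242$ the choice above is possible unless the marked nodes are $1$ and $2$. In that case $k=2$ gives $b_0=2$ and $\Xi=\{\al,\al+\al_2\}$.

Now assume type E. Let $\bar\om_k$ be the fundamental weight of $k$ in the root system $L_k$. Both $\bar\om_k$ and $\sum_{R_P\cap\Phi_Q}\ga$ are positive multiples of the projection of $\al_k$ to $\Delta_P^\perp$. The projection of $\al$ is a positive combination of these projections, so $b_0>0$ for some $k$.

Let $\al_Q$ be the $Q$-dominant root in $W_Q\al$, and let $m$ be the coefficient of $\al_k$ in $\al_Q-\al$. If $m\le1$, then $\Xi$ is a chain. Indeed, two simple roots that increase the same element of $\Xi$ pull back to roots $\delta,\delta'\in\Psi^+$ with $(\delta,\delta')\le0$. Their sum is not a root, since it pairs to $-2$ with $\al^\vee$. So they are orthogonal and $\al+\delta+\delta'\in W_Q\al$. As $\delta,\delta'\notin\Phi_P$, this gives $m\ge2$.

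The root $\al_Q$ restricts to a minuscule weight $\la$ of $L_k$, and $b_0>0$ means that $m<(\bar\om_k,\la)$. By the inverse Cartan matrices of the proper connected subdiagrams of $E_8$, we have $(\bar\om_k,\la)\le2$, except in the two cases below. Suppose that $m\ge2$.
\begin{itemize}
\item $L_k=E_7$ and $k\in\{4,5\}$. Then $\al_Q=23465431$. For the other marked node, $\bar\om_8$ is $\om_8-\om_4/5$ or $\om_8-\om_5/4$, respectively. It pairs positively with $\al$, because $m\ge2$. Since $L_8$ has type A, we may use the node $8$ instead.
\item $L_k=D_7$, $k=4$, and $\la$ is a spin weight, with $(\bar\om_k,\la)=5/2$. Then $\al_Q=13354321$ and $m=2$. This is the special case.\qedhere
\end{itemize}
\end{proof}

Fix $k$ as in the lemma. For $\xi\in W_Q\al$ set $\dep\xi=\#\{\ga\in\Phi_Q^+:\pr\ga{\xi^\vee}<0\}$. This is a constant minus the height of $\xi^\vee$. Let $w_Q$ be the longest element of $W_Q$. To an edge $vy\to v'y'$ of degree $d$, with root $\be$, we attach a \emph{source label} $\xi$ and a \emph{target label} $\xi'$:
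\[ \xi=-w_Qv^{-1}\be=y^\vee\al,\qquad \xi'=v'^{-1}\be=y'\al . \]
The equalities follow from Lemma~\ref{lem:edge}, applied to the edge and to its Poincar\'e dual. Duality exchanges the two labels. Note that the labels are determined by the pair $(v,v')$, and also by the pair $(y,y')$.

\begin{lemma}\label{lem:labels}
The edges of degree $d$ have the following properties.
\begin{itemize}
\item[(a)] The fiber drop of an edge is $b_0+\dep\xi+\dep\xi'$.
\item[(b)] If two edges have $y_1'\lessdot y_2'$, then $\dep\xi_1'\ge\dep\xi_2'$.
\item[(c)] If two edges have the same $y'$ and the same fiber drop, and $\dep\xi'>0$, then they have the same $y$.
\item[(d)] Let two edges have the same $v$. If $\ell(v_1')=\ell(v_2')$, then $\dep\xi_1=\dep\xi_2$. If $v_1'\lessdot v_2'$, then $\dep\xi_1<\dep\xi_2$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $u=v'y'$. The sets
\[ T'=\{\delta\in\Psi:u\delta>0\},\qquad T=\{\delta\in\Psi:us_\al\delta<0\} \]
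have $\dep\xi'$ and $\dep\xi$ elements, and they lie in $\Psi^+$ by Lemma~\ref{lem:edge}(b). We have $I_Q(\al)=(I(\al)\cap R_Q)\sqcup s_\al\Psi^+$. By \eqref{eq:length} for $Q$, the base drop is $\#I_Q(\al)-\#T-\#T'$. Subtracting this from the total drop $\#(I(\al)\cap R_P)$ gives (a).

By Lemma~\ref{lem:edge}(b), every $\ga>0$ with $y'\ga<0$ has $\pr\ga{\al^\vee}\le0$. Following a reduced word of $y'$, we see that $\xi'\in\Xi$. By duality $\xi\in\Xi$. In (b) we have $y_2'=y_1's_\ga$ with $\ga>0$ and $y_2'\ga<0$, so $\xi_2'-\xi_1'$ is a non-negative multiple of the positive root $y_1'\ga$. This proves (b).

In the special case, $\Xi$ consists of the roots
\[ 12233321<12243321<\genfrac{}{}{0pt}{0}{12343321}{12244321}<12344321<12354321<13354321 . \]
Its two incomparable elements have depth $3$, and their difference is not proportional to a root.

For (c), consider $z=v^{-1}s_\be v'\in W_Q$, which satisfies $yW_P=zy'W_P$. It maps $\xi'$ to $w_Q\xi$, and it keeps positive the roots of $\Phi_Q^+$ orthogonal to $\xi'$. So $z$ is determined by the labels. The two edges have the same $\xi'$, and the same $\dep\xi$ by (a). They therefore have the same $\xi$ and $y$, unless we are in the special case and $\dep\xi=3$.

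We rule out this possibility. In the special case, the roots of $\Phi_Q$ orthogonal to $\al$ form a system of type $A_6$, and $\Psi$ is the set of weights $\ep_i+\ep_j$ of $\bigwedge^2\C^7$. Use the positive system of $A_6$ defined by $u$, or equivalently by $us_\al$. Then $T'$ is an upper set and $T$ is a lower set. If $T'\ne\emptyset$ and $\#T=3$, then $\ep_1+\ep_2\in T'$ is orthogonal to the three roots of $T$, which involve only $\ep_4,\dots,\ep_7$. But no root of
\[ \Psi^+=\{\al_4,\ \al_3+\al_4,\ \al_4+\al_5,\ \al_3+\al_4+\al_5,\ \al_2+\al_3+2\al_4+\al_5\} \]
is orthogonal to three others.

For (d), let $\om$ be a dominant weight with stabilizer $W_Q$. Then
\[ v'\om=v\om-\pr\om{\al^\vee}\,vw_Q\xi . \]
Increasing $\xi$ by a simple reflection $s_\ga\in W_Q$ reflects $v'\om$ upwards in the positive root $-vw_Q\ga$. Hence $v'$ is a strictly decreasing function of $\xi\in\Xi$. Also, $v_1'\lessdot v_2'$ implies that $\xi_1-\xi_2$ is proportional to a root. Part (d) now follows from the description of $\Xi$.
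\end{proof}

\begin{prop}\label{prop:mixed}
Let $A$ lower degree by $|d|$. If the negative entries of $[D,A]$ lie at edges of degree $d$ for every nef divisor $D$, then $A=0$.
\end{prop}

\begin{proof}
Suppose that $A\ne0$. Let $\bar A$ be its component of largest base drop $a$, and let $b=|d|-a$ be the fiber drop. Negative entries of the two operators \eqref{eq:top} lie at edges of fiber drops $b$ and $b-1$, respectively. Every edge of degree $d$ has positive base drop and fiber drop at least $b_0$. If $b<b_0$, then $a>0$, and Lemma~\ref{lem:lef} kills every slice of $\bar A$. So $b\ge b_0>0$.

Consider a non-zero entry $vy\to v'y'$ of $\bar A$. By Lemma~\ref{lem:lef} applied to its block, some edge of fiber drop $b-1$ lies over $(v,v')$. In particular $a>0$. Let $s,s'$ be the depths of the labels of $(v,v')$. By the same lemma applied to the slice, some edge of fiber drop $b$ has fiber components $(y,y')$. Let $t,t'$ be the depths of its labels. Lemma~\ref{lem:labels}(a) gives $t+t'=s+s'+1$. Thus exactly one of the inequalities $t'>s'$ and $t>s$ holds.

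We claim that non-zero entries with $t'>s'$ are negative. Otherwise fix $(v,v')$ and choose a positive entry of this kind with $\ell(y')$ minimal. By Lemma~\ref{lem:labels}(c), it is the only non-zero entry of its block with target $y'$. By Lemma~\ref{lem:labels}(b) and minimality, all entries of the block with a target $y''\lessdot y'$ are non-positive. Choose $y_0\lessdot y$. Then $[1\otimes h_F,\bar A]$ is negative at $vy_0\to v'y'$, so this pair is an edge. This forces $t'=s'$, a contradiction.

The hypothesis is preserved by $A\mapsto-A^\dagger$. So non-zero entries with $t>s$ are positive. Thus a non-zero entry is negative exactly when $t\le s$.

After replacing $A$ by $-A^\dagger$ if necessary, we may assume that some slice $(y,y')$ has a negative entry. Choose such an entry $v\to v'$ with $\ell(v')$ maximal, and choose $v''\gtrdot v'$. By Lemma~\ref{lem:labels}(d), all non-zero entries of this slice with source $v$ have the same $s$, so they are all negative. By maximality, the entries of the slice with target $v''$ are non-negative. Therefore $[h_Y\otimes1,\bar A]$ is negative at $vy\to v''y'$, and this pair is an edge. Its source label has depth $t\le s$, which contradicts Lemma~\ref{lem:labels}(d).
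\end{proof}

\subsection{Deformations of a fiber}

\begin{prop}\label{prop:two}
Let $G$ be simple, with exactly two marked nodes $k$ and $l$. Then every positive basis of $\QH(X)$ induces the Schubert basis of $\QH(F_k)$.
\end{prop}

\begin{proof}
Put $Q=Q_k$, $F=F_k$, $Y=G/Q$, and $h=\s_{s_l}$. Let $r$ be the degree of the quantum parameter of $Y$. By Example~\ref{ex:min} and Section~\ref{sec:grass}, we may assume that $F$ is an odd quadric, a Lagrangian Grassmannian, or of type E. The possibilities are as follows.
\begin{itemize}
\item[(i)] $G=B_n$ with $l=k-1$ and $k<n$; or $G=F_4$ with $(k,l)=(2,1)$ or $(1,4)$; or $G=E_7$ or $E_8$ with $k<l$ and $l\ge7$.
\item[(ii)] $G=C_n$ with $k=n$ and $l\le n-2$.
\end{itemize}
In every case the other fiber $F_l$ is a projective space or has type A or D, so it is rigid. By Lemma~\ref{lem:fiber},
\begin{equation}\label{eq:modk}
g\equiv1\pmod{q_k}.
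\end{equation}

\emph{Case} (i). Give $q^d\s_{vy}$ the weight $rd_l+\ell(v)$. By \eqref{eq:length} for $Y$, the operator $h\star$ raises weights by at least one. A quantum term raises the weight by exactly one if and only if it lies over an edge of $Y$.

Let $v\to v'$ be an edge of $Y$ of degree $j$, with roots $\al,\be$ as in Lemma~\ref{lem:edge}. By part (b) of that lemma, $\al^\vee$ restricts to a coweight $\la$ of $\Phi_Q$ that is minuscule or zero on each component, and $v^{-1}s_\be v'=z_\la$. The reflection $s_\be$ joins $vz_\la y$ to $v'y$, with degree $y^{-1}\al^\vee$. We have $\ell_P(z_\la)=|\al^\vee|-rj$, so the homogeneity of \eqref{eq:seidel} shows that each of these pairs is an edge of $X$. At $q_k=1$, these edges form the matrix of multiplication by $\s_{z_\la}^{-1}$ on $\QH(F)$.

Since $\al^\vee\equiv j\al_l^\vee$ modulo the coroots of $\Phi_Q$, this multiplier is $S^j$, for a fixed Seidel class $S=\s_z$ of $F$. In case (i), the restriction of $\al_l^\vee$ to $L_k$ is not in the coroot lattice, so $S\ne1$.

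For $j=1$, the edge with fiber components $e\to z$ has degree $z_\la\al^\vee$, the lowest element of $W_Q\al^\vee$. This degree does not involve $k$. Indeed, if $\al_l$ is long, then the $Q$-dominant root $\al\in W_Q\al_l$ gives an edge $s_\al\to e$ of $Y$, and the lowest element is $\al_l^\vee$. In the only other case, $G=F_4$ and $l=4$, we have $\al=\theta$, and the lowest element is $\al_2^\vee+\al_3^\vee+\al_4^\vee$. Using the edge $s_\al\to e$, we see that the quantum power $h^r$ contains $q_l\s_z$. By \eqref{eq:modk}, its expansion in the new basis contains $q_l\tau_z$.

Set $q_k=1$ and $m_j=\dim Y+jr$. For $\eta\in\QH(X)$, let $\eta_F\in\QH(F)$ be its part of weight zero. By the above, the terms $q_l^j\s_{\pt_Y y}$ of $h^{m_j}\star\eta$ form the class
\[ n_j\,S^j\star\eta_F, \]
where $n_j$ is the coefficient of $q^j\s_\pt$ in $h^{m_j}\in\QH(Y)$. We have $n_j>0$, because $h^r$ contains $q$ in $\QH(Y)$. All terms of $h^{m_j}\star\eta$ have weight at least $m_j$. So its coefficients of the elements $q_l^j\tau_{\pt_Y y}$ are obtained by applying $g_{\pt_Y}^{-1}$ to the displayed class. This matrix fixes the class $1$.

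Choose $j\ge1$ with $S^j=1$. Among the elements $q_l^j\tau_{\pt_Y y}$, only the one with $y=e$ then occurs in $h^{m_j}=h^{m_{j-1}}\star h^r$. By positivity, the same holds for $h^{m_{j-1}}\star q_l\tau_z$. Hence $S^{j-1}\star(\tau_z)_F$ is a scalar, and therefore $(\tau_z)_F=S$. Proposition~\ref{prop:seidel} shows that $g_e=1$.

\emph{Case} (ii). Now $Y=\IG(l,2n)$, $F=\LG(n-l,2n-2l)$, and $r=\deg(q_lq_n)$. Let $\s_x$ be one of the classes $h,\kappa,\s_\zeta$ of $Y$. Since $\ell(x)<r$, Lemma~\ref{lem:fiber}(a) and \eqref{eq:modk} give $\tau_x=\s_x$. Modulo $q_l^2$, write $g=(1+q_lC)g_Q$ and $\s_x\star=\s_x+q_lN_x$, where $C$ and $N_x$ have entries in $\R[q_n]$. Then
\begin{equation}\label{eq:C}
g_Q^{-1}\bigl(N_x+[\s_x,C]\bigr)g_Q\ge0 .
\end{equation}
A curve counted by the block $v\to v'$ of $N_x$ projects to a line meeting general translates of $Y^x$, $Y^v$, and $Y_{v'}$. So this block vanishes if its base drop exceeds $r-\ell(x)$. If the drop equals $r-\ell(x)$, then it vanishes unless the corresponding invariant of $Y$ is non-zero.

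Suppose that $C$ has largest base drop $a\ge r$. Let $E$ be the lowest coefficient in $q_n$ of that component. By \eqref{eq:C} and Lemma~\ref{lem:fiber}(a), the operator $[\s_x\otimes1,E]$ is non-negative in every block where $N_x$ vanishes. All slices of $E$ are then zero, by Lemma~\ref{lem:lef} if $a>r$ and by Proposition~\ref{prop:IG}(b) if $a=r$. So every entry of $C$ has base drop less than $r$.

The block $\zeta\to e$ of \eqref{eq:C} for $h$ now reads $q_n\,g_e^{-1}g_\zeta\ge0$. Let $A$ be the coefficient of $q_n$ in $g$. We obtain $A^\zeta\ge A^e$, so Lemma~\ref{lem:fiber}(b) gives
\begin{equation}\label{eq:const}
A^v=A^e\quad\text{for all }v\le\zeta .
\end{equation}

An element $vy$ is described by writing the word $y$ in the zero positions of the word $v$. Formula \eqref{eq:LS} for $X$ reads $\s_\zeta\star=\s_\zeta+q_lZ+q_lq_n\partial$, where $Z$ is block diagonal. When $v$ has level $1$, the block $v\to v$ of $Z$ is cup product with the class $\s_{\mi\pl\cdots\pl}$ of $F$. If $A'$ is the coefficient of $q_lq_n$ in $g$, then positivity gives
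\[ \partial+[\s_\zeta,A']+[Z,A]\ge0 . \]
For $v$ of level $1$, the middle term vanishes in the block $v\to v$. By \eqref{eq:blocks} for $F$, an entry $y\to y'$ of $(A^v)_{02}$ is therefore zero unless $v(\pl y)$ and $v(\pl y')$ differ by a simple reflection of $W$.

Suppose that $(A^e)_{02}$ has a non-zero entry $y\to y'$. By Proposition~\ref{prop:IG}(a), the words $\pl y$ and $\pl y'$ differ by the $p$-th simple reflection of $F$, for some $2\le p\le n-l$. Let $v$ have $\pl$ in the positions $2,\dots,l$ and $l+p$, and zeros elsewhere. Then $v\le\zeta$, and $v(\pl y)$ and $v(\pl y')$ differ by a reflection that is not simple. This contradicts \eqref{eq:const}. Hence $A^e=0$ by Proposition~\ref{prop:IG}(a). As $F$ has no edges of higher degree, $g_e=1$.
\end{proof}

\subsection{Main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X$ have a positive basis with $g\ne1$, and choose $d$ minimal with $A_d\ne0$. By \eqref{eq:div} and Lemma~\ref{lem:lef}, edges of degree $d$ exist. By Proposition~\ref{prop:mixed}, $d$ involves only one marked node $k$. By Lemma~\ref{lem:fiber}, the induced positive basis of $\QH(F_k)$ is not the Schubert basis.

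Suppose that $L_k$ is not a connected component of $\Delta$. Then it is adjacent to a marked node $l$. Apply Lemma~\ref{lem:fiber} with $\Delta_Q=\Delta_P\cup\{\al_k,\al_l\}$. We obtain a positive basis for a flag variety of a simple group with two marked nodes, which induces the same basis of $\QH(F_k)$. This contradicts Proposition~\ref{prop:two}. So $F_k$ is a non-rigid factor of $X$ of Picard rank one.

Conversely, a tensor product of positive bases is a positive basis. So a variety with a non-rigid factor is not rigid.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classical}]
By Theorem~\ref{thm:main} we may assume that $G$ is simple and $P$ is maximal. These cases are settled by Examples \ref{ex:min} and \ref{ex:nonrigid} and Propositions \ref{prop:OG} and \ref{prop:IG}.
\end{proof}

\section{Equivariant quantum cohomology}\label{sec:equiv}

In this section $\s_w$ denotes the equivariant class of $X^w$. The classical product $\s_u\s_w$ involves only classes $\s_x$ with $x\ge w$, and the coefficient of $\s_w$ is the restriction $\s_u|_w$. For $u\le w$, this restriction is a non-zero polynomial in $t$ with non-negative coefficients \cite{Bi}.

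\begin{proof}[Proof of Theorem~\ref{thm:equiv}]
Define the $\R[t]$-linear operators $A_d$ as before, and suppose that $d$ is minimal with $A_d\ne0$. Then \eqref{eq:first} remains valid. Choose $w$ of maximal length with $A_d\s_w\ne0$, and write $A_d\s_w=\sum_u a_u\s_u$ with $a_u\in\R[t]$. By homogeneity, only elements with $\ell(u)\le\ell(w)-|d|$ occur.

The space of two-pointed stable maps of genus zero and degree $d$ has dimension $\dim X+|d|-1$. By Kleiman transversality, no such map joins $X^w$ to $X_u$ for these $u$. Hence $N_{w,d}(w\to u)=0$. Since $u\not\ge w$, the class $\s_u$ does not occur in $\s_w\cdot A_d\s_w$. By the maximality of $w$, we have $A_d(\s_w^2)=\s_w|_w\,A_d\s_w$. The coefficient of $q^d\tau_u$ in $\tau_w\star\tau_w$ is therefore $-\s_w|_w\,a_u$. It follows that every $a_u$ is non-positive on the open orthant $t>0$.

On the other hand, the coefficient of $q^d\tau_\pt$ in $\tau_\pt\star\tau_w$ is $\sum_u a_u\,\s_u|_\pt$ if $w\neq\pt$, and twice this sum if $w=\pt$. It is non-negative on the orthant, where each $\s_u|_\pt$ is positive. So all $a_u$ vanish, a contradiction.
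\end{proof}

\end{document}
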